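\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lk}{\lambda_k}
\newcommand{\beql}[1]{\begin{equation}\label{#1}}
\newcommand{\eeq}{\end{equation}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{An Improved $k$-th Derivative Estimate for Exponential Sums via
Arithmetic Progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A $k$-th derivative estimate is a bound for the sum
\[\Sigma=\sum_{n\le N}e(f(n))\]
which assumes only that $0<\lk\le f^{(k)}(x)\le A\lk$ on $(0,N)$. Its
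leading term has the shape $N\lk^{\theta}$, and one wants $\theta$ to be
as large as possible. Van der Corput's method gives $\theta=1/(2^k-2)$;
see Robert \cite{Rob} for a survey. For $k=3$, Sargos
\cite[Corollaire 4.2]{Sarg} and Gritsenko \cite{Grit} sharpened the
secondary term, obtaining
\beql{SG}
\Sigma\ll_A N\lambda_3^{1/6}+\lambda_3^{-1/3}.
\eeq

For larger $k$ the strongest results rest on the main conjecture for
Vinogradov's mean value, proved by Wooley \cite{W3} in degree $3$ and by
Bourgain, Demeter and Guth \cite{BDG} in higher degrees. It states that
\beql{vmv}
\int_{[0,1]^l}\Big|\sum_{x\le P}e(y_1x+\ldots+y_lx^l)\Big|^{l(l+1)}
d\mathbf{y}\ll_{l,\ep}P^{l(l+1)/2+\ep}.
\eeq
From this Heath-Brown \cite[Theorem 1]{HB} deduced that
\beql{hb}
\Sigma\ll_{A,k,\ep}N^{1+\ep}\big(\lk^{1/k(k-1)}+N^{-1/k(k-1)}
+N^{-2/k(k-1)}\lk^{-2/k^2(k-1)}\big)
\eeq
for all $k\ge3$. The exponent $1/12$ for $k=4$ was also found by Robert
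\cite{Rob4}.

Small cap decoupling has since improved (\ref{hb}) for certain
$N<\lk^{-1}$. This was done for $k=4$ in Heath-Brown's appendix to
\cite{DGW}. For $k\ge5$ it was done by Wang \cite[Theorem 1.1]{Wang},
using work of Jeong and Oh, under an additional hypothesis on
$f^{(k-1)}$. These results do not increase the exponent $1/k(k-1)$ of
$\lk$.

We shall increase this exponent for every $k\ge4$, with no additional
hypothesis. The other two terms of (\ref{hb}) are improved at the same
time.

\begin{theorem}\label{main}
Let $k\ge3$, and put
\[\theta_k=\frac{3(k+1)}{k^2(3k-1)}
=\frac{1}{k(k-1)}\left(1+\frac{k-3}{k(3k-1)}\right).\]
Let $f:[0,N]\to\R$ be $k$ times continuously differentiable on $(0,N)$,
with
\[0<\lk\le f^{(k)}(x)\le A\lk,\;\;\; x\in(0,N).\]
Then, for any $\ep>0$,
\[\sum_{n\le N}e(f(n))\ll_{A,k,\ep}
N^{1+\ep}\big(\lk^{\theta_k}+N^{-\theta_k}\big)+\lk^{-1/k}.\]
\end{theorem}

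Thus for $k=4,5,6$ the exponents $\tfrac1{12}$, $\tfrac1{20}$,
$\tfrac1{30}$ become $\tfrac{15}{176}$, $\tfrac{9}{175}$,
$\tfrac{7}{204}$. In general
\beql{inv}
\theta_k^{-1}=k^2-\frac{4k}{3}+\frac43-\frac{4}{3(k+1)}.
\eeq
The term $\lk^{-1/k}$ is best possible, as one sees from
$f(x)=\lk x^k/k!$ with $N=\lk^{-1/k}$. If we write $\lk=TN^{-k}$, this
term is $NT^{-1/k}$, whereas the last term of (\ref{hb}) is
$N^{1+\ep}T^{-2/k^2(k-1)}$. In this notation the theorem has the
following immediate consequence.

\begin{corollary}
Let $k\ge3$ and $N\le T\le N^{k-1}$. Suppose that $g$ is real and $k$
times continuously differentiable on an interval $I\subseteq(N,2N]$, and
that $|g^{(k)}(x)|\asymp TN^{-k}$ there. Then
\[\sum_{n\in I}e(g(n))\ll N^{1-\theta_k+\ep}.\]
\end{corollary}

For comparison, (\ref{hb}) gives the saving $N^{-1/k(k-1)}$, and does so
only for $N^{k/2}\le T\le N^{k-1}$.

Theorem \ref{main} does not determine the optimal exponent. The example
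$f(x)=(x/p)^k$, $N=p^k$, with $p$ a large prime, shows that the exponent
is at most $1/k$, while $\theta_k$ is still of order $k^{-2}$. Nor is the
middle term optimal: in parts of the range $N<\lk^{-1}$ the bounds of
\cite{DGW} and \cite{Wang} are stronger.
\bigskip

In the proof of (\ref{hb}) one approximates $f$ by Taylor polynomials on
intervals of length $H=\lk^{-1/k}$. When $N=\lk^{-1}$ this produces $N$
essentially different Weyl sums, and (\ref{vmv}) yields a saving
$N^{-1/k(k-1)}$. We restrict these sums to progressions modulo $M$, for
many $M$ of a given size $U$. Our aim is to produce $NU$ different Weyl
sums. Shifts by products $Mx$ go back to Vinogradov \cite{Vk} and Korobov
\cite{Kv}, though they are used there in another way.

Two kinds of coincidence have to be controlled. First, different
polynomials may agree on one progression. If this happened often, the
sums would be abnormally large on finer progressions, contrary to the
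estimate of order $k-1$. We prove this by an energy increment argument
and the bound of Ellenberg, Solymosi and Zahl \cite{ESZ} for tangencies
between curves. Secondly, different moduli may lead to the same
polynomial. Here we show that a suitable multiple of the second
coefficient is distributed with period about $1/M$, and use the divisor
bound.

If one could increase $U$ until the Weyl sums reached square-root size,
the exponent would be $(k+1)/k(k^2-k+2)$. We have not been able to prove
this. It is the second kind of coincidence that limits our choice of $U$.

Section \ref{sec2} sets up the average that we estimate. The two kinds of
coincidence are treated in Sections \ref{sec3} and \ref{sec4}. Section
\ref{sec5} deals with short sums, and the proof is completed in Section
\ref{sec6}.

\section{Initial Steps}\label{sec2}

We use induction on $k$. The case $k=3$ follows from (\ref{SG}), so we
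take $k\ge4$ and assume Theorem \ref{main} for the order $k-1$. We write
\[d=k-1,\;\;\; s=\frac{d(d+1)}2,\;\;\;\lambda=\lk,\;\;\;
H=\lambda^{-1/k},\;\;\;\gamma=\frac{k-3}{k(3k-1)},\]
and $\theta=\theta_k$. Thus $\theta=(1+\gamma)/2s$ and
$0<\gamma\le\tfrac1{30}$. We suppose that $H$ is large and that
$H\le N\le H^k$. Implied constants may depend on $A$, $k$ and $\ep$. The
notation $a\lesssim b$ means that $a\ll N^{\ep}b$ for every $\ep>0$, and
$\|x\|$ is the distance from $x$ to the nearest integer. We put
$\alpha_j(x)=f^{(j)}(x)/j!$.

We identify a point $Y=(y_1,\ldots,y_l)$ of $\T^l=(\R/\Z)^l$ with the
polynomial $Y(x)=y_1x+\ldots+y_lx^l$. If $P\ge2$ and $P'\le P$ then
\beql{comp}
\mathbf{1}_{[0,P')}(x)=\int_0^1c(\eta)e(\eta x)\,d\eta\;\;\;(x\in\Z),
\;\;\;\mbox{with}\;\;\; c(\eta)\ll\min(P,\|\eta\|^{-1}).
\eeq
By orthogonality, (\ref{vmv}) remains true when weights $|b_x|\le1$ are
inserted. Hence (\ref{comp}) and H\"older's inequality give
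\beql{max}
\int_{\T^l}\max_{P'\le P}\Big|\sum_{0\le x<P'}b_xe(Y(x))\Big|^{l(l+1)}dY
\ll P^{l(l+1)/2+\ep}.
\eeq

From here until the end of Section \ref{sec4} we assume that
\beql{range}
H^{11/5}\le N\le H^k.
\eeq
Choose an integer $n\in[1,N-3H]$ uniformly at random. Independently
choose $\eta_j$ uniformly from $[-H^{-j},H^{-j}]$ for $1\le j\le d$, and
set
\[X(x)=\sum_{j=1}^d(\alpha_j(n)+\eta_j)x^j.\]
Taylor's theorem shows that
\beql{tay}
\frac{d}{dx}\big(f(n+x)-X(x)\big)\ll H^{-1}\;\;\;(0\le x\le2H).
\eeq

For $Y\in\T^d$ and integers $0\le a<M$ we put
\[Y_{M,a}(x)=Y(a+Mx)-Y(a).\]
The map $Y\mapsto Y_{M,a}$ is a surjective endomorphism of $\T^d$, with
kernel of order $M^s$. Let $\nu_M$ be the probability density of
$X_{M,a}$ on $\T^d$, where $a$ is uniform and independent of the earlier
choices. Then
\beql{push}
\nu_{Mq}(Y')=q^{-s-1}\sum_{0\le a<q}\;\sum_{Y:\,Y_{q,a}=Y'}\nu_M(Y)
\eeq
for all positive integers $M$ and $q$. Finally we write
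\[S(Y;P)=P^{-1}\sum_{0\le x<P}e(Y(x)),\;\;\;\;\;
\delta=\int_{\T^d}|S(Y;H)|\,\nu_1(Y)\,dY.\]
Our main task is to prove the following bound.

\begin{lemma}\label{key}
In the range (\ref{range}) we have $\delta\lesssim N^{-\theta}$.
\end{lemma}

For the proof we may assume that $\delta\ge N^{-\theta}$, and we do so
until the end of Section \ref{sec3}.

The size of a Weyl sum on the progressions modulo $r$ is measured by
\[\cE_r(Y;P)=\sum_{c\bmod r}\big|S(Y+cx/r;P)\big|^2
=\frac1r\sum_{0\le a<r}\Big|\frac rP
\sum_{\substack{0\le x<P\\ x\equiv a\bmod r}}e(Y(x))\Big|^2.\]
For $r\le P$ we then have
\beql{Er}
\cE_r(Y;P)=\frac1r\sum_{0\le a<r}\big(|S(Y_{r,a};P/r)|+O(r/P)\big)^2.
\eeq
The induction hypothesis gives a bound for this whose first term does not
depend on the modulus.

\begin{lemma}\label{ms}
Let $\Theta=N^{-1/k(k-2)}$. If $rM\le H$ then
\[\int_{\T^d}\cE_r(Y;H/M)\,\nu_M(Y)\,dY\lesssim\Theta+rM/H.\]
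\end{lemma}

By (\ref{push}) and (\ref{Er}) it is enough to treat $r=1$. Partial
summation, using (\ref{tay}), and Cauchy's inequality bound the integral
by
\[\ll\frac{M^2}{H^2}\max_{P'\le H/M}
\Ex\,\Big|\sum_{0\le x<P'}e(f(n+a+Mx))\Big|^2.\]
When we expand the square, the diagonal terms contribute $O(M/H)$. The
other terms involve sums
\[\sum_{n\le N-3H}e\big(f(n+t_1)-f(n+t_2)\big)\]
with integers $0\le t_2<t_1\le2H$. The $d$-th derivative of the phase
lies between $(t_1-t_2)\lambda$ and $A(t_1-t_2)\lambda$. Since
$\theta_d\ge1/d(d-1)$, the theorem for the order $d$ shows that each such
sum is
\[\lesssim NH^{-1/(d-1)}+N^{1-1/d(d-1)}+H^{k/d}\ll N\Theta,\]
by (\ref{range}). This proves Lemma \ref{ms}.
\bigskip

We call a modulus $M$ {\em good}, with constant $C$, if there are a
measurable set $\Omega\subseteq\T^d$ and numbers $D,\beta>0$ with the
following properties. On $\Omega$ we have
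\[\nu_M(Y)\ge D\;\;\;\mbox{and}\;\;\;|S(Y;H/M)|\ge\beta,\]
and the number $\rho=D|\Omega|$ satisfies
\beql{good}
\rho\beta^2\ge\frac{\delta^2}{(\log N)^C},\;\;\;\;\;
\frac{\rho^2\beta^{2s}}{D}\ge
\Big(\frac MH\Big)^s\frac{N\delta^{2s}}{(\log N)^C}.
\eeq
Note that $\rho\le1$. Every constant $C$ that arises in this way will
depend only on $k$.

\begin{lemma}\label{one}
The modulus $1$ is good.
\end{lemma}

According to Heath-Brown \cite[Lemma 3]{HB}, the number of pairs
$m,n\le N$ with $\|\alpha_j(m)-\alpha_j(n)\|\le2H^{-j}$ for $1\le j\le d$
is
\[\ll(N+\lambda N^2+\lambda^{-2/k})\log N\ll N\log N.\]
(The value of $H$ used there is no larger than ours.) It follows that
$\int\nu_1^2\ll H^sN^{-1}\log N$. The non-zero values of $\nu_1$ lie in
$O(\log N)$ dyadic ranges. Dividing $\nu_1$ and $|S|$ dyadically, we find
$\Omega$, $D$ and $\beta$ with
\[\rho\beta\gg\delta(\log N)^{-2},\;\;\;\;\;\rho D\ll H^sN^{-1}\log N.\]
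Since $\rho\beta^2\ge(\rho\beta)^2$ and
$\rho^2\beta^{2s}/D\ge(\rho\beta)^{2s}/\rho D$, the lemma follows.

\section{Progressions to a prime modulus}\label{sec3}

In this section we show that a good modulus remains good when multiplied
by almost any prime of a suitable size. Throughout, $q$ is a large prime
and
\[\kappa=\frac{9}{5k},\;\;\;\mbox{so that}\;\;\;\kappa<\tfrac12\;\;\;
\mbox{and}\;\;\;(d+1)\kappa=\tfrac95.\]

\begin{lemma}\label{tang}
Let $\cC$ be a set of $n\le q^{9/5}$ polynomials over $\F_q$, of degree
less than $d$. For $g\in\cC$ and $a\in\F_q$ let $m(g,a)$ be the number of
$h\in\cC$ with $h(a)=g(a)$ and $h'(a)=g'(a)$. Then for any $L\ge1$ we
have
\[\#\{(g,a):m(g,a)>L\}\ll n^{3/2}L^{-1/2}.\]
\end{lemma}

Ellenberg, Solymosi and Zahl \cite[Theorem 1]{ESZ} consider
$n\le c_dq^2$ irreducible plane curves of degree at most $d$, in
characteristic $q$. They show that there are $O_d(n^{3/2})$ pairs
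consisting of a curve and a point at which it is tangent to another of
the curves, both being smooth there. Applied to the graphs $y=g(x)$, this
is the case $L=1$.

For $1<L\le n$ we use the standard device of random sampling, keeping
each polynomial with probability $1/L$. If $m(g,a)>L$, then with
probability $\gg1/L$ we keep both $g$ and another polynomial tangent to
it at $a$. The number $n'$ of polynomials kept satisfies
$\Ex\,n'^{3/2}\ll(n/L)^{3/2}$. The lemma therefore follows from the case
$L=1$.
\bigskip

For $0\le j\le d$ let $G_j=\{\Delta\in\T^d:q^j\Delta=0\}$. When $j\ge1$
and $\Delta\in G_j$, we write $\partial_j\Delta\in\F_q[x]$ for the
reduction of the derivative $q^j\Delta'(x)$. As $q>d$, the homomorphism
$\partial_j$ has kernel $G_{j-1}$.

Let $\cK_a$ be the kernel of $Y\mapsto Y_{q,a}$. Its elements satisfy
\[\Delta(x)-\Delta(a)=\sum_{i=1}^d c_iq^{-i}(x-a)^i\]
with $c_i\in\Z$. Hence $\cK_a\subseteq G_d$, and
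\beql{van}
(x-a)^{j-1}\mid\partial_j\Delta\;\;\;\mbox{for all}\;\;\;
\Delta\in G_j\cap\cK_a.
\eeq

In the next lemma $P$ is fixed, and we omit it from the notation.

\begin{lemma}\label{orth}
Let $q\nmid r$, $b>0$ and $1\le j\le d$. Let $V$ be a subset of a coset
of $G_j$, with elements that are distinct modulo $G_{j-1}$. Suppose that
$\cE_r(Y)\ge b$ for all $Y\in V$.
\begin{enumerate}
\item[(i)] If $j=1$ and $\#V\le q^{1/2}$, then $\cE_{rq}(Y)\gg b\,\#V$
for all $Y\in V$.
\item[(ii)] If $\cE_{rq}(Y)\le bq^{\kappa}$ and
$\cE_{rq^j}(Y)\le bq^{j\kappa}$ for all $Y\in V$, then
$\#V\ll q^{j\kappa}$.
\end{enumerate}
\end{lemma}

Fix any $Y_0\in V$. For $y$ modulo $q^j$, let $F(y)\in\mathbb{C}^r$ have
the components
\[\frac{q^j}{P}\sum_{\substack{0\le x<P\\ x\equiv y\bmod q^j}}
e(Y_0(x)+cx/r)\;\;\;\;\;(c\bmod r).\]
Since $q\nmid r$, Parseval's identity gives
$q^{-j}\sum_y|F(y)|^2=\cE_{rq^j}(Y_0)$.

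For each $Y\in V$ we shall choose a set $B_Y$ of classes modulo $q$. We
put $\psi_Y(y)=0$ on these classes, and $\psi_Y(y)=e(Y(y)-Y_0(y))$
elsewhere. Let
\[v_Y=q^{-j}\sum_{y\bmod q^j}F(y)\psi_Y(y).\]
If $B_Y$ is empty then $|v_Y|^2=\cE_r(Y)$. In that case the contributions
to $v_Y$ from the individual classes modulo $q$ have squared norms
summing to $\cE_{rq}(Y)/q$. In general we therefore have
\beql{vY}
|v_Y|\ge b^{1/2}-\big(\cE_{rq}(Y)\,\#B_Y/q\big)^{1/2}.
\eeq
Writing $|v_Y|$ as the inner product of $v_Y$ with a unit vector, and
applying Cauchy's inequality in $y$, we obtain the
Hal\'asz--Montgomery inequality
\beql{HM}
\Big(\sum_{Y\in V}|v_Y|\Big)^2\le\cE_{rq^j}(Y_0)\sum_{Y,Y'\in V}
\Big|q^{-j}\sum_{y\bmod q^j}\psi_Y(y)\overline{\psi_{Y'}(y)}\Big|.
\eeq

Put $n=\#V$ and $g_Y=\partial_j(Y-Y_0)$. The $n$ polynomials $g_Y$ are
distinct. Consider a term of (\ref{HM}) with $Y\ne Y'$. If $j=1$ and the
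sets $B_Y$ are empty, it is $O(q^{-1/2})$ by Weil's bound. If $j\ge2$ we
use the usual evaluation of complete sums to prime power moduli
\cite[Lemmas 12.2 and 12.3]{IK}. A class $a$ modulo $q$ contributes
nothing unless $a$ is one of the $O(1)$ zeros of $g_Y-g_{Y'}$. A simple
zero contributes at most $q^{-j/2}$. A multiple zero contributes at most
$q^{-1}$, trivially.

When $j\le2$ we take every $B_Y$ to be empty. Then (\ref{HM}) becomes
\[n^2b\ll\cE_{rq^j}(Y_0)\,(n+n^2q^{-j/2}),\]
which proves (i). For (ii), suppose that $V$ has at least
$C_1q^{j\kappa}$ elements, where $C_1$ is a large constant. We may then
assume from the outset that $n=\lceil C_1q^{j\kappa}\rceil$. For large
$q$ we have $n\le\min(q^{j/2},q^{9/5})$. If $j\le2$ the last display
gives $n\ll q^{j\kappa}$, with a constant independent of $C_1$. This is a
contradiction.

If $j\ge3$ we put $L=q^2/n$ and $B_Y=\{a:m(g_Y,a)>L\}$. Lemma \ref{tang}
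gives $\sum_Y\#B_Y\ll n^2/q$. Hence at least half of the $Y\in V$ satisfy
\[\cE_{rq}(Y)\,\#B_Y/q\ll bnq^{\kappa-2}\ll C_1bq^{-1/5},\]
and for these (\ref{vY}) gives $|v_Y|\ge\tfrac12b^{1/2}$. By Lemma
\ref{tang} and a dyadic division, the multiple zeros contribute at most
\[q^{-1}\sum_{(Y,a):\,m(g_Y,a)\le L}\big(m(g_Y,a)-1\big)
\ll q^{-1}n^{3/2}L^{1/2}=n\]
to the double sum in (\ref{HM}). That sum is therefore $O(n)$, and we
reach the same contradiction. This proves Lemma \ref{orth}.
\bigskip

We now set
\[U=N^{\gamma},\;\;\;\;\;
r_0=\Theta N^{1/k-\gamma}=N^{(2k+1)(k-3)/k(k-2)(3k-1)}.\]
A calculation shows that
\beql{r0}
N^{2\theta}\Theta=r_0^{(3k+4)/k(2k+1)}\le r_0^{16/9k}
=r_0^{\kappa-1/45k}.
\eeq
We put $Q=\tfrac12U^{1/\ell}$, where the integer $\ell=\ell(k)$ is so
large that
\beql{Qc}
(2Q)^d\le r_0^{1/90k}.
\eeq
In particular $(2Q)^d\Theta\le1$.

\begin{lemma}\label{step}
Let $M\le U/2Q$ be good, with constant $C$. Then for all but $O(1)$
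primes $q\in(Q,2Q]$ the modulus $Mq$ is good, with a constant depending
only on $C$ and $k$.
\end{lemma}

Let $\Omega,D,\beta,\rho$ be the data for $M$, and put $P=H/M$. We first
find a modulus $r$ at which $\cE_r$ has stopped growing quickly. We begin
with $r=1$ and $\Omega^*=\Omega$, so that
\beql{inc}
\cE_r(Y)\ge\beta^2r^{\kappa}\;\;\;(Y\in\Omega^*).
\eeq
Suppose there are a prime $q\in(Q,2Q]$ and an integer $1\le j\le d$ such
that $\cE_{rq^j}(Y)>\beta^2(rq^j)^{\kappa}$ on a subset of $\Omega^*$ of
measure at least $|\Omega^*|/2d$. We then replace $r$ by $rq^j$, and
$\Omega^*$ by this subset, and repeat. Property (\ref{inc}) is preserved.

We claim that the process stops while $r<r_0$. Otherwise, after $O(1)$
steps we would have $r_0\le r\le(2Q)^dr_0$ and $|\Omega^*|\gg|\Omega|$.
Since $H\ge N^{1/k}$ we would also have $rM/H\le(2Q)^d\Theta\le1$. Then
(\ref{good}), (\ref{inc}) and Lemma \ref{ms} would give
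\[N^{-2\theta}r_0^{\kappa}\lesssim\rho\beta^2r^{\kappa}
\ll\int_{\T^d}\cE_r(Y)\,\nu_M(Y)\,dY\lesssim(2Q)^d\Theta,\]
contradicting (\ref{r0}) and (\ref{Qc}). Thus the final $r$ has $O(1)$
prime factors, and $|\Omega^*|\gg|\Omega|$.

Now fix a prime $q\in(Q,2Q]$ with $q\nmid r$, and put
$b=\beta^2r^{\kappa}$. On at least half of $\Omega^*$ we have
$\cE_{rq^j}(Y)\le bq^{j\kappa}$ for all $1\le j\le d$. From this half we
select a subset $\Omega_1$, with
$|\Omega_1|\gg|\Omega|(\log N)^{-d}$, having the following property.
There are integers $n_1,\ldots,n_d$ such that every coset of $G_j$ which
meets $\Omega_1$ contains between $n_j$ and $2n_j$ cosets of $G_{j-1}$
which meet $\Omega_1$. To achieve this we make a dyadic selection for
$j=1,\ldots,d$ in turn. The $j$-th selection discards whole cosets of
$G_j$, so it does not disturb the earlier ones. Lemma \ref{orth}(ii) shows
that
\[n_j\ll q^{j\kappa}\;\;\;(1\le j\le d).\]

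Lemma \ref{orth}(i), with $1$ and $\beta^2$ in place of $r$ and $b$, now
gives $\cE_q(Y)\gg n_1\beta^2$ on $\Omega_1$. We have
$q/P\le N^{\gamma-1/k}=N^{-2k\theta/3}=o(\beta)$. So (\ref{Er}) and a
dyadic division produce a number $\beta'$, and a set $Z$ of pairs
$(Y,a)\in\Omega_1\times\{0,\ldots,q-1\}$ of relative measure $\tau$, such
that
\beql{Zp}
|S(Y_{q,a};P/q)|\ge\beta'\;\;\mbox{on }Z,\;\;\;\;\;
\tau\beta'^2\gg n_1\beta^2/\log N.
\eeq

We next limit the number of pairs with the same image $Y_{q,a}$. For
$2\le j\le d$ let $m_j(Y,a)$ be the number of cosets of $G_{j-1}$ which
meet
\[\Omega_1\cap\big(Y+(G_j\cap\cK_a)\big).\]
Consider a coset $Y_0+G_j$ which meets $\Omega_1$. The cosets of
$G_{j-1}$ within it that meet $\Omega_1$ correspond to distinct
polynomials $g=\partial_j(Y-Y_0)$. Each of them contains
$\asymp n_1\cdots n_{j-1}$ points of $\Omega_1$.

If $j\ge3$, then (\ref{van}) gives $m_j(Y,a)\le m(g,a)$. By Lemma
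\ref{tang} the pairs with $m_j>L$ have relative measure
$\ll n_j^{1/2}q^{-1}L^{-1/2}\ll L^{-1/2}$. If $j=2$, then (\ref{van})
gives $\sum_a(m_2(Y,a)-1)\le2dn_2\le q$, because distinct polynomials
agree at fewer than $d$ points. So the pairs with $m_2>L$ have relative
measure $O(L^{-1})$. Consequently there is a set $Z'\subseteq Z$, of
relative measure at least $\tau/2$, on which $m_2\ll\tau^{-1}$, and
$m_j\ll\tau^{-2}$ for $3\le j\le d$.

Fix $a$ and a coset of $\cK_a$, and consider those $Y$ in this coset for
which $(Y,a)\in Z'$. They lie in a single coset of $G_d$. Descending
through $G_{d-1},\ldots,G_0$, we see that there are
$O(n_1\tau^{3-2d})$ of them. Hence the function
\[\nu'(Y')=Dq^{-s-1}\,\#\{(Y,a)\in Z':Y_{q,a}=Y'\}\]
is $O(Dq^{-s}n_1\tau^{3-2d})$. It is at most $\nu_{Mq}$ by (\ref{push}),
and its integral is at least $\tfrac12\tau D|\Omega_1|$. A last dyadic
division gives a set $\Omega'$ and a number $D'>0$ such that
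$D'\le\nu'\le2D'$ on $\Omega'$, and
\[\rho':=D'|\Omega'|\gg\rho\tau(\log N)^{-d-1},\;\;\;\;\;
D'\ll Dq^{-s}n_1\tau^{3-2d}.\]
On $\Omega'$ we have $\nu_{Mq}\ge D'$ and $|S(Y';H/Mq)|\ge\beta'$. Apart
from bounded powers of $\log N$, it follows from (\ref{Zp}) that
\[\rho'\beta'^2\gg n_1\rho\beta^2,\;\;\;\;\;
\frac{\rho'^2\beta'^{2s}}{D'}\gg
n_1^{s-1}\tau^{2d-1-s}\,q^s\,\frac{\rho^2\beta^{2s}}{D}.\]
Since $n_1\ge1$, $\tau\le1$ and $s\ge2d-1$, we obtain (\ref{good}) for
$Mq$. This completes the proof of Lemma \ref{step}.

\section{Separating the moduli}\label{sec4}

In this section $M$ runs over all the integers in $(2^{-\ell}U,U]$. We
show that the densities $\nu_M$ are concentrated on almost disjoint sets.

\begin{lemma}\label{sep}
For any $L\ge1$ there are measurable sets $F_M\subseteq\T^d$ such that
\[\sum_M\mathbf{1}_{F_M}(Y)\lesssim L\;\;\;(Y\in\T^d),\;\;\;\;\;
\sum_M\int_{\T^d\setminus F_M}\nu_M(Y)\,dY\lesssim U/L.\]
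\end{lemma}

We put
\[P=H/U,\;\;\;\;\; R=U^2(1+U^d\lambda N),\;\;\;\;\;\Xi=P^{d-1}/R.\]
Since $U\le H^{k\gamma}=H^{(d-2)/(3d+2)}$ we have $U^{2d+4}\le P^{d-2}$.
This inequality is the reason for our choice of $\gamma$. We also have
$\lambda N\le1$, $H^2U^2\le N^{10/11+1/15}\le N$, and
$H^2U^{d+2}\lambda\le1$. Hence
\beql{RX}
PR\le4\Xi\;\;\;\mbox{and}\;\;\; H^2R\le2N.
\eeq

Let $u\in\R$ be the leading coefficient of $X$. Since
$\alpha_d'\asymp\lambda$, it lies in an interval $I$ with
$|I|\asymp\lambda N$. The integers $n$ compatible with a given $u$ differ
by $O(H)$, so the density of $u$ is $O(1/|I|)$. Let $n(u)$ be the least
of these integers, or $1$ if there are none. Since
$\alpha_{d-1}'=d\alpha_d$, the coefficients of $x^d$ and $x^{d-1}$ in
$X_{M,a}$ are
\[w=M^du,\;\;\;\;\;
z=M^{d-1}\big(\alpha_{d-1}(n(u))+dut\big)+O(P^{1-d}),\]
where $t=n-n(u)+a\ll H$. Conditionally on $u$, the integer $t$ is
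uniformly distributed modulo $M$.

For $w\in\T$ let $\xi(w)$ be the least positive integer $\xi$ with
$\|d\xi w\|\le1/\Xi$. Dirichlet's theorem gives $\xi(w)\le\Xi$. If
$Y\in\T^d$ has top coefficients $w$ and $z$, we define
\[\pi(Y)=\xi(w)z\in\T.\]
The important point is that this map does not depend on $M$.

Given $M$ and $u\in I$, take $\xi=\xi(M^du)$ and let $\zeta$ be the
nearest integer to $d\xi M^du$. By (\ref{RX}),
\[\pi(X_{M,a})=\xi M^{d-1}\alpha_{d-1}(n(u))+\frac{\zeta t}{M}+O(1/R).\]
Put $g=g(M,u)=\gcd(\zeta,M)$ and $M'=M/g$. We round the first term on the
right to a point of the cyclic subgroup of $\T$ of order
$M'\lceil R/M'\rceil\asymp R$. This determines a coset $\Gamma(M,u)$ of
$M'^{-1}\Z/\Z$ in that subgroup. Conditionally on $u$, the point
$\pi(X_{M,a})$ lies within $c_0/R$ of a uniformly distributed point of
$\Gamma(M,u)$, where $c_0\ge1$ is a constant.

We claim that
\beql{gcd}
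{\rm meas}\{u\in I:g(M,u)=g\}\ll|I|/g
\eeq
for each $g\mid M$. We may suppose that $g\ge2$. For the relevant $u$,
the number $x=dM^du/g$ lies within $1/g\xi\Xi$ of a reduced fraction with
some denominator $\xi\le\Xi$. The open intervals of radius $1/2\xi\Xi$
about these fractions are disjoint, and have length at most $1/\Xi$. On
the other hand, $x$ ranges over an interval of length
\[\gg U^{d-1}\lambda N=\frac{N}{H^2R\,\Xi}\gg\frac1\Xi,\]
by (\ref{RX}). The claim follows.

Now fix $w\in\T$. There are $O(R/U)$ pairs $(M,u)$ with $u\in I$ and
$M^du\equiv w$ modulo $1$. We call the resulting pairs
$(M,\Gamma(M,u))$ the {\em combs} over $w$. The weight of a comb is the
number of $u$ which produce it. For powers of two $G$ and $W$, we say
that a comb has type $(G,W)$ if $G\le g<2G$ and its weight lies in
$[W,2W)$. There are $O(\log^2N)$ types.

Fix a type, and let $\cC(w)$ be the set of combs of this type over $w$.
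Let $\omega(w,y)$ be the number of $(M,\Gamma)\in\cC(w)$ for which
$\Gamma$ has a point within $c_0/R$ of $y$. A suitable multiple of a
Fej\'er kernel gives a trigonometric polynomial $\Psi$, of degree at most
$R$, such that
\[0\le\Psi(y)\ll(1+R\|y\|)^{-2},\;\;\;\mbox{and}\;\;\;
\Psi(y)\ge1\;\;\mbox{for}\;\;\|y\|\le3c_0/R.\]
We write
\[\psi(y)=\sum_{(M,\Gamma)\in\cC(w)}\;\sum_{c\in\Gamma}\Psi(y-c)
=\sum_{M,M'}\psi_{M,M'}(y),\]
where $\psi_{M,M'}$ collects the combs with given $M$ and with
$\#\Gamma=M'$. Then
\[\sigma:=\int_{\T}\psi\ll\frac{U\,\#\cC(w)}{GR}\ll1.\]

The points $c$ occurring in $\psi_{M,M'}$ are spaced $\gg1/R$ apart, so
$\psi_{M,M'}\ll1$. Moreover $\psi_{M,M'}$ has period $1/M'$, so its
frequencies are multiples of $M'$. By the divisor bound, a non-zero
frequency can therefore occur for only $\lesssim G$ pairs $(M,M')$.
Parseval's identity and Cauchy's inequality yield
\[\int_{\T}\psi^2\lesssim\sigma^2+G\sum_{M,M'}\int_{\T}\psi_{M,M'}^2
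\ll G\sigma\ll\frac{U\,\#\cC(w)}{R}.\]
If $y$ and $y'$ are both within $c_0/R$ of $c$, then
$\omega(w,y)\le\psi(y')\Psi(y'-c)$. Averaging over $y'$, we deduce that
\beql{ov}
\sum_{(M,\Gamma)\in\cC(w)}\;\sum_{c\in\Gamma}\;
\max_{\|y-c\|\le c_0/R}\omega(w,y)\ll R\int_{\T}\psi^2
\lesssim U\,\#\cC(w).
\eeq

Define a random variable $\omega_M$ to be $\omega(M^du,\pi(X_{M,a}))$ if
the comb $(M,\Gamma(M,u))$ has the chosen type, and to be $0$ otherwise.
To estimate its mean we change variable from $u$ to $w$. Each comb in
$\cC(w)$ arises from $\asymp W$ values of $u$, and has $\asymp U/G$
points. Thus (\ref{ov}) and (\ref{gcd}) give
\begin{eqnarray*}
\sum_M\Ex\,\omega_M&\lesssim&\frac{G}{|I|\,U^d}\int_{\T}W\,\#\cC(w)\,dw\\
&\ll&\frac{G}{|I|}\sum_M{\rm meas}\{u\in I:G\le g(M,u)<2G\}\;\lesssim\;U.
\end{eqnarray*}

Finally we define $F_M$. A point $Y$ with leading coefficient $w$ belongs
to $F_M$ if, for some type, we have $\omega(w,\pi(Y))\le L$ and there is
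a comb $(M,\Gamma)\in\cC(w)$ with a point within $c_0/R$ of $\pi(Y)$.
Each $Y$ then lies in $O(L\log^2N)$ of the sets $F_M$. If
$X_{M,a}\notin F_M$, then $\omega_M>L$ for one of the types. Lemma
\ref{sep} now follows from Markov's inequality.

\section{Short sums}\label{sec5}

It remains to cover the range in which the term $\lambda^{-1/k}$ matters.
We need the following part of Baker \cite[Lemma 4.6]{B1}, which is
restated in \cite[Lemma 1]{B2}. The coprimality condition imposed there
may be removed by dividing out a common factor.

\begin{lemma}\label{baker}
Let $P'$ be an integer which is large in terms of $d$ and $\ep$. Suppose
that $\|ry_j\|\le P'^{1-j}/4d^4$ for $2\le j\le d$, where $r$ is a
positive integer, and that
\[W=\Big|\sum_{1\le x\le P'}e(y_1x+\ldots+y_dx^d)\Big|
>r^{1-1/d}P'^{\ep}.\]
Then there is a positive integer $r'\le(P'/W)^dP'^{\ep}$ with
$\|r'y_d\|\le W^{-d}P'^{\ep}$.
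\end{lemma}

Our goal in this section is the following estimate.

\begin{lemma}\label{short}
If $H\le N\le H^{11/5}$ then $\Sigma\ll N^{1-\theta+\ep}+H$.
\end{lemma}

We now put
\[K=N^{d\theta},\;\;\;\;\; L=\max(H,K^{d-1}),\;\;\;\;\;
P=(\lambda L)^{-1/d}.\]
The number $d(d-1)\theta=(1+\gamma)(k-2)/k$ lies in $[\tfrac12,1]$, so
$L\le N\le L^2$. We also have $\lambda L^{3+1/(d-1)}\le1$. This is clear
when $L=H$. When $L=K^{d-1}$ it follows from the inequality
$\tfrac{11}{5}\cdot\tfrac{31}{30}(3k-5)\le k^2$, valid for $k\ge4$.
Consequently
\beql{KL}
\lambda L^3=o(1),\;\;\;\;\;\lambda KL^3\le1,\;\;\;\;\; K\le P\le H.
\eeq

Let $J$ be the set of $x\in(0,N)$ such that
$|r\alpha_d(x)-b|\le K\lambda L$ for some integers $b$ and
$1\le r\le K$. We may take $b/r$ to be reduced. Distinct fractions of
this kind differ by at least $K^{-2}$, while
$K^2(\lambda N+K\lambda L)\ll\lambda L^3=o(1)$. So at most one fraction
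occurs, and $J$ is an interval, possibly empty.

We first estimate the sum over $J$. The points with
$|\alpha_d(x)-b/r|\le H^{-d}$ contribute $O(H)$. The remainder of $J$
splits into intervals on which
$\beta<|\alpha_d(x)-b/r|\le2\beta$. There are at most two for each
$\beta=2^iH^{-d}\le K\lambda L/r$, where $i\ge0$. On each class
$n=ry+c$ the factor $e(bn^d/r)$ is constant. The function
$f(ry+c)-b(ry+c)^d/r$ has $d$-th derivative of constant sign, and of size
$\asymp r^d\beta$. By the theorem for the order $d$, the interval
contributes
\[\ll N^{1+\ep}\big((r^d\beta)^{\theta_d}+(r/N)^{\theta_d}\big)
+\beta^{-1/d}.\]
By (\ref{KL}) we have $r^d\beta\le K^d\lambda L\le L^{-1}\le K^{1-d}$, so
that $(r^d\beta)^{\theta_d}\le N^{-\theta}$. By (\ref{inv}) we have
$\theta^{-1}\ge d+\theta_d^{-1}$, so that
$(K/N)^{\theta_d}\le N^{-\theta}$. The terms $\beta^{-1/d}$ sum to
$O(H)$. Thus the contribution from $J$ is acceptable.

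The complement of $J$ consists of at most two intervals. For integers
$n\in(0,N)\setminus J$ we put
\[W(n)=\max_{P'\le c_1P}\Big|\sum_{1\le x\le P'}
e\big(\alpha_1(n)x+\ldots+\alpha_d(n)x^d\big)\Big|,\]
where $c_1>0$ is a small constant. Averaging over shifts $x\le c_1P$ and
summing by parts, we see that these intervals contribute
\beql{rest}
\ll H+P^{-1}\sum_{n\notin J}W(n).
\eeq
We may ignore those $n$ for which $W(n)\le N^{-\theta+\ep}P$. Let $\cA$
be the set of the remaining $n$ in a closed interval
$I_0\subset(0,N)$ of length at most $L$. Let $\mathcal{N}$ be the number
of pairs $m,n\in\cA$ with
\beql{close}
\|\alpha_j(m)-\alpha_j(n)\|\le2P^{-j}\;\;\;(1\le j\le d-1).
\eeq
We shall show that $\mathcal{N}\ll L\log L$.

We claim first that, for a given $n$, the solutions $m\in\cA$ of
(\ref{close}) are more than $P$ apart. Suppose that $m$ and $m+t$ are
solutions, with $0<t\le P$. Since $\lambda P^k\le1$, Taylor's theorem
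gives
\[\Big\|\sum_{i=j+1}^d\binom ij t^{i-j}\alpha_i(m)\Big\|\ll P^{-j}
\;\;\;(1\le j\le d-1).\]
We multiply by $d!/(j+1)!$ and use downward induction on $j$, to find
that $\|(d!/j!)\,t\alpha_{j+1}(m)\|\ll P^{-j}$. Thus
$\|d!\,t\alpha_j(m)\|\ll P^{1-j}$ for $2\le j\le d$. Moreover
$W(m)>N^{\ep}P^{1-1/d}$, since $K\le P$. If $c_1$ is small enough we may
therefore apply Lemma \ref{baker}, with $r=d!\,t$ and with $\ep/2$ in
place of $\ep$. It produces $r'\le K$ with
$\|r'\alpha_d(m)\|\le KP^{-d}=K\lambda L$. This is impossible, because
$m\notin J$.

Next we write $v=\alpha_{d-1}$, so that $v''\asymp\lambda$, and we fix
$x_0\in I_0$. For a pair satisfying (\ref{close}), let $t=m-n$ and let
$z$ be the nearest integer to $v(m)-v(n)$. As $P^{1-d}=\lambda LP$, we
have $z=tv'(x_0)+O(\lambda L^2)$. For two such pairs it follows that
$zt'-z't\ll\lambda L^3=o(1)$, and so $zt'=z't$. Hence there is a single
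real number $\mu$ such that $z=\mu t$ for every pair. With
$v_1(x)=v(x)-\mu x$ we then have
\[|v_1(m)-v_1(n)|\le2\lambda LP.\]

Let $x_1$ be the point where $v_1$ attains its minimum on $I_0$. Then
$|v_1'(x)|\gg\lambda|x-x_1|$ on $I_0$. By symmetry we need only count
pairs with $|m-x_1|\ge|n-x_1|$. For a given $n$, the integer $m$ is then
confined to two intervals of length $O(LP/|n-x_1|)$. By our first claim
there are $O(L/(1+|n-x_1|))$ choices for $m$. Summing over $n$ gives
$\mathcal{N}\ll L\log L$.

We finish as in \cite[\S2]{HB}, but in degree $d-1$. Put
$s'=d(d-1)/2$. For $Y\in\T^{d-1}$ let
\[W^*(Y)=\max_{P'\le P}\Big|\sum_{1\le x\le P'}
e\big(Y(x)+\alpha_d(x_0)x^d\big)\Big|.\]
Let $\nu(Y)$ be the number of $n\in\cA$ with
$\|\alpha_j(n)-y_j\|\le P^{-j}$ for all $j<d$. For each such $n$, partial
summation gives $W(n)\ll W^*(Y)$, because
$\alpha_d(n)-\alpha_d(x_0)\ll\lambda L=P^{-d}$. We have
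$\int\nu\ll LP^{-s'}$ and $\int\nu^2\ll\mathcal{N}P^{-s'}$. So H\"older's
inequality and (\ref{max}) yield
\[\sum_{n\in\cA}W(n)\ll P^{s'}\int_{\T^{d-1}}W^*\nu
\lesssim PL^{1-1/s'}\mathcal{N}^{1/2s'}
\lesssim PL^{1-1/d(d-1)}\le PLN^{-\theta}.\]
We sum over $O(N/L)$ intervals $I_0$ and insert the result into
(\ref{rest}). This proves Lemma \ref{short}.

\section{Proof of the Theorem}\label{sec6}

We begin with Lemma \ref{key}, for which we may assume that
$\delta\ge N^{-\theta}$. Starting from Lemma \ref{one}, we apply Lemma
\ref{step} a total of $\ell$ times. This gives $\gg U(\log N)^{-\ell}$
good moduli $M=q_1\cdots q_{\ell}$ in $(2^{-\ell}U,U]$, all with the same
constant. Let $\Omega_M,D_M,\beta_M,\rho_M$ be their data. By
(\ref{good}) we have $N^{-1}\le\rho_M\le1$. So for some $\rho$ there are
$\gg U(\log N)^{-\ell-1}$ of these moduli with $\rho\le\rho_M\le2\rho$.

We apply Lemma \ref{sep} with $L=N^{\ep}/\rho$. For at least half of the
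moduli just selected, the integral of $\nu_M$ outside $F_M$ is at most
$\rho/2$. For these we have $D_M|\Omega_M\cap F_M|\ge\rho_M/2$. If
$S^*(Y)$ denotes the maximum of $|S(Y;H/M)|$ over $2^{-\ell}U<M\le U$,
then (\ref{good}) shows that
\[\int_{F_M}S^*(Y)^{2s}\,dY\ge\frac{\rho_M\beta_M^{2s}}{2D_M}
\gtrsim\rho^{-1}\Big(\frac UH\Big)^sN\delta^{2s}.\]
We sum over these $M$, and use Lemma \ref{sep} and (\ref{max}), to obtain
\[U\rho^{-1}\Big(\frac UH\Big)^sN\delta^{2s}
\lesssim L\int_{\T^d}S^*(Y)^{2s}\,dY
\lesssim N^{\ep}\rho^{-1}\Big(\frac UH\Big)^s.\]
Since $\ep$ is arbitrary, $\delta\lesssim(NU)^{-1/2s}=N^{-\theta}$. This
proves Lemma \ref{key}.
\bigskip

We can now prove Theorem \ref{main}. It is trivial if $H\ll1$ or
$N\le H$, and Lemma \ref{short} covers $H\le N\le H^{11/5}$. Suppose next
that (\ref{range}) holds. We have
\[\Sigma=\lceil H\rceil^{-1}\sum_{n\le N-3H}\;\sum_{0\le x<H}e(f(n+x))
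+O(H).\]
Partial summation using (\ref{tay}), followed by (\ref{comp}), gives
\begin{eqnarray*}
\Sigma&\ll& H+\frac NH\max_{P'\le H}\Ex\,\Big|\sum_{0\le x<P'}e(X(x))\Big|\\
&\ll& H+N(\log H)\sup_{\eta\in\R}\Ex\,|S(X+\eta x;H)|.
\end{eqnarray*}
The last expectation is the quantity $\delta$ formed with
$f(x)+\eta x$, a function which satisfies the same hypotheses as $f$.
Lemma \ref{key} therefore gives $\Sigma\ll H+N^{1-\theta+\ep}$.

Finally, if $N>H^k=\lambda^{-1}$ we split the sum into $O(\lambda N)$
sums, with lengths between $H^k/3$ and $H^k$. By the case just treated,
each of them is $O(\lambda^{-1+\theta-\ep})$. Hence
$\Sigma\ll N^{1+\ep}\lambda^{\theta}$. This completes the induction, and
with it the proof of Theorem \ref{main}.

\end{document}
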